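\documentclass[10pt]{amsart}
\usepackage[top=1.3in,bottom=1.3in,left=1.1in,right=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\QQ{\mathbf{Q}}\def\ZZ{\mathbf{Z}}\def\FF{\mathbf{F}}\def\Adel{\mathbf{A}}
\def\rmH{\mathrm{H}}\def\rmR{\mathrm{R}}\def\rmG{\mathrm{G}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}\def\cS{\mathcal{S}}\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}
\def\sX{\mathsf{X}}\def\sY{\mathsf{Y}}\def\sZ{\mathsf{Z}}\def\sE{\mathsf{E}}\def\sA{\mathsf{A}}\def\sD{\mathsf{D}}
\def\fm{\mathfrak{m}}\def\fp{\mathfrak{p}}\def\Ubar{\overline{U}}
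\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}\def\St{\mathrm{St}}
\def\ad{\mathrm{ad}\,}\def\Ad{\mathrm{Ad}}\def\Fr{\mathrm{Fr}}\def\fin{\mathrm{fin}}
\def\pr{\mathrm{pr}}\def\ext{\mathrm{ext}}\def\CH{\mathrm{CH}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\length}{length}

\begin{document}

\title[Triple products and the Tate conjecture]{Diagonal cycles over function fields and the Tate conjecture for triple products of elliptic curves in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E_1,E_2,E_3$ be non-isotrivial and geometrically non-isogenous elliptic curves over a global function field of odd characteristic. Under a local hypothesis, which holds for instance when the curves are semistable, we prove that a simple central zero of their triple product $L$-function is accounted for by an algebraic cycle on $E_1\times E_2\times E_3$. This is the rank one case of the Tate conjecture for the triple product motive. The cycle comes from a modular curve, and we show that it is non-zero by raising the level of all three automorphic forms at one place. As an application we obtain the Tate conjecture for fibre products of three elliptic surfaces in analytic rank at most one.
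\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The theorem of Gross and Zagier \cite{GZ} turns a simple zero of the $L$-function of an elliptic curve into a rational point of infinite order. Over global function fields the same is known through the work of R\"uck--Tipp, Ulmer, Yun--Zhang and Qiu \cite{RT,Ulm,YZ,Qiu}, and there it is a case of the Tate conjecture for elliptic surfaces. The first analogue in higher codimension concerns three elliptic curves. The conjectures of Beilinson and Bloch predict that a simple central zero of their triple product $L$-function comes from a homologically trivial cycle of codimension two on their product, see \cite{Blo,BST}. Gross and Kudla \cite{GK} proposed to find it in the modified diagonal \cite{GS} of a modular curve. Over a function field the prediction amounts to the Tate conjecture for the essential part of $\rmH^4$ of a fibre product of three elliptic surfaces. We prove it in this article under Assumption \ref{ass} below.

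Over number fields, a height formula for the diagonal cycle under local hypotheses is the subject of \cite{YZZ}. Over function fields, Wei \cite{Wei14} treated the central value of the triple product $L$-function. The geometric approach to derivatives in \cite{LW}, see also \cite[Remark 1.4]{ChW}, concerns everywhere unramified local systems, and so does not reach non-isotrivial elliptic curves. Shnidman and Sweeting \cite{SS} prove by degeneration that diagonal cycles in certain families are non-zero. We know of no earlier result over function fields that produces the cycle from the zero of the $L$-function.

We do not compute heights. Our strategy is the one W.~Zhang \cite{Zha} used for Heegner points: raise the level so that the Selmer group vanishes, show that a period is a unit, and return by a congruence of the kind proved by Bertolini and Darmon \cite{BD}. Level raising for diagonal cycles over $\QQ$ is studied in \cite{LT} and \cite{Wang}. From \cite{Wang} we take the device of working in the new part of the cohomology at Iwahori level, but we do not use the reciprocity laws stated there.

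\subsection{Main results}
Let $C$ be a smooth projective geometrically connected curve over $k=\FF_q$, with $q$ odd, and let $F=k(C)$. Let $E_1,E_2,E_3$ be elliptic curves over $F$ and $A=E_1\times E_2\times E_3$. Let $U\subset C$ be a dense affine open set over which they extend to abelian schemes $\cE_i$ and $\cA$. For a prime $\ell\nmid q$ put
\[
T_i=T_\ell E_i,\qquad T=T_1\otimes T_2\otimes T_3(-1),\qquad V=T\otimes\QQ_\ell .
\]
The projector $\varepsilon=\prod_i\frac12(1-[-1]_{E_i})$ cuts out the summand $\rmH^1(\Ubar,V)$ of $\rmH^4(\overline{\cA},\QQ_\ell(2))$. Let $L(s)$ be the $L$-function of $\rmH^1(E_1)\otimes\rmH^1(E_2)\otimes\rmH^1(E_3)$. Its centre is $s=2$.

\begin{ass}\label{ass}
The curves $E_i$ are non-isotrivial and pairwise non-isogenous over $\overline F$. Moreover at least one of the following holds:
\begin{enumerate}
\item[(a)] the three curves are semistable;
\item[(b)] $q\equiv1\pmod{12}$;
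\item[(c)] there is a place at which all three curves have split multiplicative reduction.
\end{enumerate}
\end{ass}

In cases (b) and (c) arbitrary additive reduction is allowed. Under the assumption, the order of $L(s)$ at $s=2$ is the multiplicity of $1$ as an eigenvalue of Frobenius on $\rmH^1(\Ubar,V)$. It is odd, for example, when the curves are semistable and have exactly one common bad place, at which all three are split.

\begin{thm}\label{main}
Suppose that Assumption \ref{ass} holds and that $L(s)$ has a simple zero at $s=2$. Then there is a cycle $Z\in\varepsilon\CH^2(A)_\QQ$ with the following properties.
\begin{enumerate}
\item For every $\ell\nmid q$, the Abel--Jacobi class of $Z$ is non-zero and spans the space of Tate classes $\rmH^1(U,V)=\rmH^1(\Ubar,V)^{\rmG_k}$.
\item No non-zero multiple of $Z$ is algebraically equivalent to zero over $\overline F$.
\end{enumerate}
\end{thm}

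\begin{cor}\label{tate}
Suppose that Assumption \ref{ass} holds, and that $L(s)$ and the three $L(E_i,s)$ vanish to order at most one at their centres. Then the Tate conjecture holds in codimension two for the fourfold $\cA$. It also holds for every smooth projective compactification of $\cA$ whose boundary components are smooth and geometrically birational to products of curves.
\end{cor}

We do not treat isogenous curves, characteristic two, or triples that satisfy none of (a), (b), (c).

\subsection{Outline of the proof}
To change the sign of the functional equation one has to raise the level of all three forms at the same place $\fp$. The unramified local cohomology of $T/\ell$ at $\fp$ then has dimension three, whereas for Heegner points it has dimension one. This causes two difficulties.

First, the Selmer rank after level raising can be $0$ or $2$. The answer depends on a self-linking invariant of $\fp$, similar to the spin of a prime ideal \cite{FIMR}. In \S\ref{sec:selmer} we show that for places of degree one this invariant is governed by a local system on $U$ with large unipotent monodromy. So we can arrange rank $0$ after extending the constant field, which is harmless for the Tate conjecture. We then deduce in \S\ref{sec:period} that a Gross--Kudla period at the raised level is an $\ell$-adic unit.

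Second, we do not compare this period with the localization of the diagonal class itself. We show in \S\ref{sec:rec} that if all diagonal classes vanish, then there is a secondary Selmer class whose localization at $\fp$ has coordinates $(0,I,0)$, where $I$ is the period. As the Selmer group is a line in a different direction, $I$ vanishes modulo $\ell$. This contradiction proves the theorem.

\subsection{Notations and conventions}
A bar over a scheme denotes base change to an algebraic closure of its ground field. We write $\Fr$ for arithmetic Frobenius, $q_v$ for the norm of a place $v$, $\Adel$ for the ad\`eles of $F$, and $\mathrm{ad}$ for trace zero endomorphisms. We put $S=C-U$, $W_i=T_i/\ell$ and $W=T/\ell$. The Weil pairings give an alternating self-duality $T\cong T^\vee(1)$. We denote by $\cO$ the ring of integers of a sufficiently large finite extension of $\QQ_\ell$, with normalized valuation $\ord$. The \emph{unit part} of a module with an operator is its generalized eigenspace for the eigenvalue $1$.

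We fix $\overline\QQ_\ell\cong\mathbf C$. We use freely the isogeny theorem \cite{Zar} and the Langlands correspondence for $\GL_2$, including temperedness and local-global compatibility \cite{Laf}. The Galois representation $\rho_\pi$ of a cuspidal representation $\pi$ of $\PGL_2(\Adel)$ is normalized to have cyclotomic determinant, and $\pi_i$ corresponds to $T_i$. Until \S\ref{sec:app} we keep the hypotheses of Theorem \ref{main}.

\section{Selmer groups and admissible places}\label{sec:selmer}
\subsection{Cycle classes and root numbers}
The isogenies $[\ell^n]$ form a $T_i$-torsor over $\cE_i$, trivialized along the zero section. Let $\kappa_i\in\rmH^1(\cE_i,T_i)$ be its class. The pull-back $f^*\kappa_i$ is additive in $f$, and $(af)^*\kappa_i=a(f^*\kappa_i)$ for an endomorphism $a$. For a codimension two cycle $Z$ on $A$ with closure $\mathcal Z$ in $\cA$, put
\[
\theta(Z)=\int_{\cA/U}\mathrm{cl}(\mathcal Z)\cup\kappa_1\cup\kappa_2\cup\kappa_3\in\rmH^1(U,T).
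\]
Up to sign, its image in $\rmH^1(U,V)=\varepsilon\rmH^4(\cA,\QQ_\ell(2))$ is the Abel--Jacobi class of $\varepsilon Z$. It can be computed on any dense open subset of $U$, since restriction is injective on $\rmH^1$. If $X$ is a smooth projective curve over $F$ with morphisms $f_i:X\to E_i$, the class of the image of $X$ is
\[
\theta(f_1,f_2,f_3)=\int_{X/F}f_1^*\kappa_1\cup f_2^*\kappa_2\cup f_3^*\kappa_3 .
\]

The map $\rmH^1_c(\Ubar,V)\to\rmH^1(\Ubar,V)$ is an isomorphism in weight zero. So for every $\ell\nmid q$ the unit parts of these two spaces are lines, which this map identifies and Poincar\'e duality pairs perfectly. They do not change when $U$ shrinks.

Let $\Sigma$ be the set of places at which the local root number of $\pi_1\times\pi_2\times\pi_3$ is $-1$. It has odd cardinality. By Prasad's theorem \cite{Pra}, $v\notin\Sigma$ if and only if $\pi_{1,v}\otimes\pi_{2,v}\otimes\pi_{3,v}$ has a non-zero invariant linear form. If $v\in\Sigma$, the three $\pi_{i,v}$ are discrete series and their Jacquet--Langlands transfers have such a form.

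\begin{lemma}\label{reduce}
It suffices to prove Theorem \ref{main} in case \textup{(c)}.
\end{lemma}
\begin{proof}
In cases (a) and (b) no $\pi_{i,v}$ is supercuspidal. In case (b) this is because at a place of potentially good reduction inertia acts through a tame cyclic group of order dividing $12$, so the local Galois image is abelian. Hence at $v\in\Sigma$ we have $\pi_{i,v}=\St\otimes\xi_i$, with $\xi_i^2=1$ and $\xi_1\xi_2\xi_3=1$. Extend the $\xi_i$ to global characters with the same two properties and twist the $E_i$ by them. The new curves satisfy (c). Their product is a twist of $A$ by a cocycle with values in the kernel of the product map $\{\pm1\}^3\to\{\pm1\}$. This group acts trivially on the image of $\varepsilon$, so $V$, $\varepsilon\CH^2(A)_\QQ$ and $\theta$ are unchanged.
\end{proof}

From now on we fix a place $\infty$ as in (c). Then $\infty\in\Sigma\subset S$. We shrink $U$ so that $S\ne\{\infty\}$ and there is an \'etale map $z:U\to\mathbb A^1$.

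\subsection{Good primes}
\begin{definition}
A prime $\ell$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] $\ell\nmid 6q(q^{12}-1)\prod_{v\in S}(q_v^2-1)$.
\item[(G2)] The image of $\pi_1(\Ubar)$ acting on $W_1\oplus W_2\oplus W_3$ is $\SL_2(\FF_\ell)^3$.
\item[(G3)] The unit part of $\rmH^1(\Ubar,W)$ is a line, and that of each $\rmH^1(\Ubar,\ad W_i)$ is zero.
\item[(G4)] For $v\in S$ we have $\rmH^0(F_v,W)=\rmH^0(F_v,\ad W_i(1))=0$. If $\pi_{i,v}$ is a discrete series, then also $\rmH^0(F_v,\ad W_i)=0$.
\end{enumerate}
\end{definition}

\begin{lemma}
All but finitely many primes are good.
\end{lemma}
\begin{proof}
By Igusa's theorem the geometric image on each $W_i$ is $\SL_2(\FF_\ell)$ for large $\ell$. Suppose that (G2) fails infinitely often. By Goursat's lemma there are $i\ne j$ such that $\ad W_i\cong\ad W_j$ over $\Ubar$ for infinitely many $\ell$. Over $U$ they then differ by a character, which is trivial as both take values in $\mathrm{SO}_3$. So $a_v(E_i)^2=a_v(E_j)^2$ for all $v\in U$, and the rational Tate modules are quadratic twists of each other. This contradicts the isogeny theorem.

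Let $\Lambda$ be $T$ or $\ad T_i$. Given (G2), the module $\rmH^1(\Ubar,\Lambda)$ is free with reduction $\rmH^1(\Ubar,\Lambda/\ell)$, because $U$ is affine. The characteristic polynomial of $\Fr$ on it is rational and independent of $\ell$. It has a simple root at $1$ if $\Lambda=T$, and no root at $1$ if $\Lambda=\ad T_i$, where the weights are positive. This gives (G3).

Now let $\Lambda$ be $T$, $\ad T_i(1)$ or $\ad T_i$, and let $v\in S$. Inertia acts on $T_i$ through a finite group of order prime to $\ell$ and a unipotent operator. By the Tate parametrization, for large $\ell$ this operator is trivial or non-trivial modulo $\ell$. Its Jordan type on $\Lambda$ is then the same modulo $\ell$ as in characteristic zero, so taking inertia invariants commutes with reduction. The characteristic polynomial of Frobenius on these invariants is rational and independent of $\ell$. It does not vanish at $1$: by weights in the first two cases, and in the third because the parameter of a discrete series has only scalar endomorphisms. This gives (G4).
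\end{proof}

We fix a good prime $\ell$. By (G2) and (G3), $\rmH^1(U,W)$ is a line $\FF_\ell s$ and $\rmH^1(U,\ad W_i)=\rmH^2(U,\ad W_i)=0$.

\begin{lemma}\label{rigid}
Let $v\in S$. Let $\rho$ be a lift of $W_i|_{\rmG_{F_v}}$ to $\cO$ with cyclotomic determinant, and let $\pi'_v$ be the corresponding representation of $\PGL_2(F_v)$. If $\pi_{i,v}$ is a discrete series, then $\pi'_v\cong\pi_{i,v}$. Otherwise $\pi'_v$ and $\pi_{i,v}$ are principal series with isomorphic restrictions to $\PGL_2(\cO_{F_v})$. In both cases $\pi'_v$ has irreducible reduction.
\end{lemma}
\begin{proof}
By (G4) and local duality $\rmH^2(F_v,\ad W_i)=0$, so $\rmH^1$ and $\rmH^0$ have the same dimension. For a discrete series it is zero, and the lift is unique.

Otherwise $T_i$ is a representation of the abelian group $\Gamma=\rmG_{F_v}/I^0$, where $I^0$ is the kernel of the action of inertia and has index prime to $\ell$ in inertia. The deformations of $W_i$ as a representation of $\Gamma$ are unobstructed, and their tangent space also has dimension $\dim\rmH^0$. So every lift factors through $\Gamma$. Its two characters agree with those of $T_i$ on inertia and modulo the maximal ideal. By (G4) their ratio is not congruent to $|\cdot|^{\pm1}$. The irreducibility statements now follow from (G1) and \cite{Vig}.
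\end{proof}

\subsection{Admissible places}
Let $\fp\in U(k)$ be a place whose Frobenius has eigenvalues $q$ and $1$ on each $W_i$. Its eigenvalues on $W$ are $q^{-1},1,q,q^2$, which are distinct by (G1). The fixed space is
\[
W^0=L_1\oplus L_2\oplus L_3,
\]
where the line $L_j$ is the product of the $q$-eigenline of $W_j$ and the fixed lines of the other two factors. For $c\in\rmH^1(F_\fp,W)$, let $\fin(c)$ be the projection to $W^0$ of the value of $c$ on a lift of Frobenius. It does not depend on the lift, since $c$ maps inertia into the $q$-eigenspace.

\begin{definition}
Such a place $\fp$ is \emph{admissible} if $\fin:\rmH^1(U-\fp,W)\to W^0$ is injective.
\end{definition}

\begin{proposition}\label{admissible}
After a suitable finite extension of the constant field, $L(s)$ still has a simple zero, $\ell$ is still good, and there is an admissible place.
\end{proposition}
\begin{proof}
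\emph{Step 1: a local system.} On $U\times U$ let $\cW=\pr_2^*W$, let $i$ be the diagonal and $j$ its complement. The Kummer class of $\pr_1^*z-\pr_2^*z$ gives a splitting $i^*\rmR j_*j^*\cW\cong W\oplus W(-1)[-1]$. Let $\cK$ be the fibre of the resulting map $\rmR j_*j^*\cW\to i_*W$. Apply $\rmR^1\pr_{1*}$ to $j_!j^*\cW\to\cK\to\rmR j_*j^*\cW$ to obtain sheaves $\cB'\to\cB\to\cB''$ on $U$. Their formation commutes with base change, since these complexes are built from $\cW$ and sheaves on the diagonal. The stalks of $\cB'$ and $\cB''$ at $x$ are $\rmH^1(\Ubar,x;W)$ and $\rmH^1(\Ubar-x,W)$. With $H=\rmH^1(\Ubar,W)$, the sheaf $\cB$ is a local system with a filtration
\[
W\subset\cB'\subset\cB,\qquad \cB'/W=H,\qquad\cB/\cB'=W(-1)=W^\vee,\qquad\cB/W=\cB''.
\]

Let $\iota:H^\vee=\rmH^1_c(\Ubar,W)\to H$ be the natural map. It is a symmetric bilinear form on $H^\vee$, because $W$ is symplectic. Its kernel is built from inertia invariants at $S$, so by (G4) it is an isomorphism on unit parts. In particular $\iota\ne0$. Poincar\'e duality identifies the dual of $\cB''$, whose stalk is $\rmH^1_c(\Ubar-x,W)$, with the pull-back of the extension $\cB'$ along $\iota$.

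\emph{Step 2: monodromy.} Let $N$ be the kernel of $\pi_1(\Ubar)\to\SL_2(\FF_\ell)^3$. An element $n\in N$ acts unipotently on $\cB$. On $\cB'$ it acts through $\mu(n)\in\Hom(H,W)$, which up to sign is evaluation of cocycles at $n$. By the duality above it acts on $\cB''$ through $-\iota\mu(n)^t\in\Hom(W^\vee,H)$. The map $\mu:N\to\Hom(H,W)$ is surjective, because $W$ is absolutely irreducible and $\rmH^1(\SL_2(\FF_\ell)^3,W)=0$, a central element acting as $-1$.

The commutator of $n,n'\in N$ acts on $\cB$ as $1+\nu$, where
\[
\nu=\pm\bigl(\mu(n)\,\iota\,\mu(n')^t-\mu(n')\,\iota\,\mu(n)^t\bigr)\in\Hom(W^\vee,W)=W\otimes W .
\]
Take $\mu(n)=w\otimes h$ and $\mu(n')=w'\otimes h$ with $\iota(h,h)\ne0$. We see that $1+\nu$ is the action of an element of $N$ for every alternating tensor $\nu$.

\emph{Step 3: a Frobenius element.} By (G2) there is $\sigma\in\pi_1(U)$ of degree one acting on each $W_i$ with eigenvalues $q$ and $1$. The unit part of $\cB$ for $\sigma$ has graded pieces $W^0$, $\FF_\ell s$ and $(W^0)^\vee$. On the first two, $\sigma-1$ sends $s$ to a vector $w\in W^0$. Since $\mu$ is surjective, we can multiply $\sigma$ by an element of $N$ to make $w\ne0$. By duality, the map $(W^0)^\vee\to\FF_\ell s$ induced by $\sigma-1$ has kernel the plane $w^\perp$. So $\sigma-1$ induces a map $w^\perp\to W^0/\FF_\ell w$, that is, a bilinear form $\beta$ on $w^\perp$. We have $\cB^\sigma=W^0$ if $\beta$ is non-degenerate.

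By Step 2 we can add to $\beta$ any multiple of a non-zero alternating form $J$ on $w^\perp$. As $\det(\beta+cJ)$ is a polynomial of degree two in $c$, we may assume that $\cB^\sigma=W^0$.

\emph{Step 4.} Let $m\equiv1$ modulo a sufficiently divisible integer. Over $\FF_{q^m}$ the places of $S$ stay inert, the local Galois images on the $W_i$ are unchanged, and $\Fr^m=\Fr$ on the modules in (G3). So $\ell$ remains good, and by (G3) the zero of $L(s)$ remains simple. If $m$ is large, the Chebotarev theorem gives $\fp\in U(\FF_{q^m})$ whose Frobenius acts on $\cB$ and the $W_i$ as a conjugate of $\sigma$.

Replace $k$ by $\FF_{q^m}$. The map $\rmH^1(U-\fp,W)\to\rmH^1(k,W)=W^0$ given by the splitting in Step 1 is $\fin$. So a class in its kernel lifts to $\rmH^1(U,\cK|_{\fp\times U})$. The image of the lift in the stalk of $\cB$ is fixed by Frobenius, hence lies in $W$. Thus the class vanishes on $\Ubar-\fp$. It is zero because $\rmH^0(\Ubar,W)=0$.
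\end{proof}

Until \S\ref{sec:proof} we work over this extension. We fix an admissible place $\fp$ and put $U'=U-\fp$ and $S'=S\cup\{\fp\}$. We write $k'$ for the quadratic extension of $k$, and $F'_\fp$ for the corresponding extension of $F_\fp$. As $\fin(s)\ne0$, we can number the three curves so that
\begin{equation}\label{notL2}
\fin(s)\notin L_2 .
\end{equation}

\section{Arithmetic level raising for modular curves}\label{sec:curves}
\subsection{Review of Drinfeld and Drinfeld--Stuhler curves}
Let $D$ and $B$ be the quaternion algebras over $F$ ramified at $\Sigma-\{\infty\}$ and at $\Sigma\cup\{\fp\}$ respectively. We identify them away from $\infty$ and $\fp$, and let $G$ be the adjoint group of $B^\times$. For $v\ne\infty$ let $K_v\subset D_v^\times/F_v^\times$ be $\PGL_2(\cO_{F_v})$ if $v\in U$, and a sufficiently deep principal congruence subgroup if $v\in S$. Put $K=\prod K_v$.

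Let $X$ be the moduli curve of $D$-elliptic sheaves of level $K$, divided by the centre and compactified if $D$ is split. Let $Y$ be the same curve with Iwahori level at $\fp$, and let $d_1,d_2:Y\to X$ be the degeneracy maps. These curves need not be geometrically connected. The following facts are standard. See \cite{Dri,Gek} for split $D$, \cite{LRS,Boy} for the other case, and \cite{Qiu} for a uniform account.

\begin{proposition}\label{facts}
\begin{enumerate}
\item We have $\rmH^1(\overline X,\overline\QQ_\ell)=\bigoplus_\pi(\pi^{D,\infty})^K\otimes\rho_\pi^\vee$, and similarly for $Y$. Here $\pi$ runs over the cuspidal representations of $\PGL_2(\Adel)$ with $\pi_\infty=\St$ that have a transfer $\pi^D$ to $D$. The action on geometric components is through the reduced norm.
\item The curve $X$ has a smooth projective model over $U$. Let $\sX$ be its fibre at $\fp$, with Frobenius morphism $\Phi$ and supersingular locus $\sZ$. The curve $Y$ has a regular projective model over $U$, smooth over $U'$. Its fibre $\sY$ at $\fp$ is the union of two copies $i_1(\sX)$ and $i_2(\sX)$ that cross transversally along $i_2(\sZ)$, and
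\[
d_1i_1=d_2i_2=\mathrm{id},\qquad d_2i_1=d_1i_2=\Phi .
\]
\item The points of $\sZ$ are defined over $k'$. Compatibly with the Hecke operators away from $S'$, they form the set $G(F)\backslash G(\Adel)/K_B$, where $K_B=G(F_\infty)K^\fp\,\cO_{B_\fp}^\times$. The stabilizers in $G(F)$ are trivial.
\end{enumerate}
\end{proposition}

Let $\cS$ be the module of $\ZZ_\ell$-valued functions on $\sZ(k')$. For functions on this set put
\[
\langle g,g'\rangle=\sum_xg(x)g'(x),\qquad I(g_1,g_2,g_3)=\sum_xg_1(x)g_2(x)g_3(x).
\]
The second sum is the \emph{Gross--Kudla period}. The Hecke operators $\mathrm T_v$, for $v\in U'$, are self-adjoint on $\cS$ and on the cohomology of $\overline X$ and $\overline Y$. Let $\fm_i$ be the ideal generated by $\ell$ and the $\mathrm T_v-a_v(E_i)$. By (G2) the $\fm_i$ are distinct and not Eisenstein, so localization at $\fm_i$ kills $\rmH^0$ and $\rmH^2$ of all our curves.

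\begin{lemma}\label{param}
Every element of $(\rmH^1(\overline X,\ZZ_\ell)_{\fm_i}\otimes T_i)^{\rmG_F}$ is a $\ZZ_\ell$-linear combination of classes $f^*\kappa_i$ with $f:X\to E_i$. The same holds for $Y$.
\end{lemma}
\begin{proof}
By the isogeny theorem the invariants are spanned by homomorphisms $h$ from the Jacobian to $E_i$. By (G2) there is a place $v$ such that $\mathrm T_v$ preserves each geometric component and $\mathrm T_v-q_v-1\notin\fm_i$. Then $x\mapsto h(\mathrm T_vx-(q_v+1)x)$ is a morphism that induces $h\circ(\mathrm T_v-q_v-1)$.
\end{proof}

\subsection{Deformation rings}
Let $\Lambda$ be a lisse sheaf of free $\cO$-modules on $U'$ whose reduction has no geometric invariants. Then $\rmH^1(\Ubar',\Lambda)$ is free and its formation commutes with change of coefficients. Hence
\begin{equation}\label{length}
\length\rmH^1(U',\Lambda\otimes\QQ_\ell/\ZZ_\ell)=\ord\det(1-\Fr\mid\rmH^1(\Ubar',\Lambda)).
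\end{equation}
By duality and the trace formula, the right side is the valuation of the $L$-function of $\Lambda^\vee(1)$ over $U'$ at $0$.

For the rest of this section we fix $i$ and put $\fm=\fm_i$. Let $\rho_R$ be the universal deformation of $W_i$ over $U'$ with cyclotomic determinant, and let $R$ be its ring of coefficients. Let $\sigma$ be a lift of Frobenius at $\fp$ and $\tau$ a generator of tame inertia. Since $q^2\not\equiv1\pmod\ell$, the relation $\sigma\tau\sigma^{-1}=\tau^q$ shows as in \cite{Ram} that in a suitable basis
\[
\rho_R(\sigma)=\begin{pmatrix}q\alpha&0\\0&\alpha^{-1}\end{pmatrix},\qquad
\rho_R(\tau)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad t(\alpha-1)=0,
\]
with $t$ and $\alpha-1$ in the maximal ideal.

\begin{lemma}\label{ring}
We have $R=\ZZ_\ell[t]/(tP(t))$, where $P$ is monic with distinct non-zero roots and $q+1-a_\fp(E_i)$ divides $P(0)$. In particular $\deg P>0$. The point $t=0$ gives $T_i$. A root $t_0$ of $P$ gives a cuspidal representation $\pi'$ with $\pi'_\fp=\St$, and
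\[
\ord L^{S'}(1,\pi',\Ad)=\ord\bigl(t_0P'(t_0)\bigr).
\]
\end{lemma}
\begin{proof}
By de Jong's theorem \cite[Theorems 1.2 and 3.5]{dJ}, $R$ is finite and flat over $\ZZ_\ell$. The quotient $R/(t)$ classifies deformations over $U$, so it is $\ZZ_\ell$ because $\rmH^1(U,\ad W_i)=0$. Thus $t$ generates $R$, and $R$ has the stated form for some monic $P$.

Each $\cO$-point $\rho$ of $R$ is automorphic, hence pure. The cotangent module of $R$ at $\rho$ is dual to $\rmH^1(U',\ad\rho\otimes\QQ_\ell/\ZZ_\ell)$, which is finite by \eqref{length} and weights. So $tP$ has simple roots. At a root $t_0$ of $P$ we have $\alpha=1$, and the cotangent module is $\cO/t_0P'(t_0)$. This gives the last assertion.

At $t=0$ the cotangent module is $\ZZ_\ell/P(0)$. As $\rmH^2(U,\ad W_i)=0$, the residue map
\[
\rmH^1(U',\ad T_i\otimes\QQ_\ell/\ZZ_\ell)\longrightarrow\rmH^0(k,\ad T_i(-1)\otimes\QQ_\ell/\ZZ_\ell)
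\]
at $\fp$ is surjective. Its target is isomorphic to $\ZZ_\ell/(\alpha^2-1)$, and $q+1-a_\fp(E_i)=(1-q\alpha)(1-\alpha^{-1})$ is a unit multiple of $\alpha^2-1$.
\end{proof}

\subsection{Supersingular points}
Let $\sE_i$ be the fibre of $\cE_i$ at $\fp$ and $\phi$ its Frobenius endomorphism. Let $u_i:T_i\to W_i/(\phi-1)\cong\FF_\ell$ be the projection. In this subsection and in \S\ref{sec:rec}, special fibres are viewed over $k'$. Since $1-\phi^2$ kills $\sE_i(k')$, we have a relative class
\[
\kappa'_i=(1-\phi^2)^*\kappa_i\in\rmH^1(\sE_i,\sE_i(k');T_i).
\]
The class $u_i\kappa_i$ is that of an isogeny onto $\sE_i$ with kernel $\FF_\ell$, and $1-\phi^2$ factors through this isogeny. The factorization trivializes the torsor $u_i\kappa'_i$ and restricts to a surjective homomorphism $\chi_i:\sE_i(k')\to\FF_\ell$. With the appropriate sign for $\chi_i$ we therefore have
\begin{equation}\label{chi}
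u_i\kappa'_i=\partial\chi_i,
\end{equation}
where $\partial$ is the boundary map of the pair. By (G1), $\chi_i$ spans $\Hom(\sE_i(k'),\FF_\ell)$.

Let $\ext$ be the map $\rmH^*(\sX,\sZ)\cong\rmH^*(\sY,i_1(\sX))\to\rmH^*(\sY)$ given by the second component. Let $\delta=\ext\circ\partial:\cS\to\rmH^1(\overline\sY,\ZZ_\ell)\subset\rmH^1(\overline Y,\ZZ_\ell)$. A morphism $f:X\to E_i$ extends to the smooth models. On $\sY$, the morphism $fd_2-\phi fd_1$ is zero on the first component and equals $(1-\phi^2)f$ on the second. Hence
\begin{equation}\label{ES}
d_2^*f^*\kappa_i=\phi\,d_1^*f^*\kappa_i+\ext(f^*\kappa'_i)\quad\text{in }\rmH^1(\sY,T_i).
\end{equation}

Put $M_0=\rmH^1(\overline X,\ZZ_\ell)_\fm$, $M=\rmH^1(\overline Y,\ZZ_\ell)_\fm$ and $r=\dim(\pi_i^{D,\infty})^K$. The ring $R$ is reduced and generated by traces, so the Hecke algebra acts on these modules and on $\cS_\fm$ through $R$. The \emph{new part} $M^\bullet$ is the submodule of $M$ killed by $P(t)$. The second statement below is a form of the theorem of Ihara and Ribet \cite{Iha,Rib}.

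\begin{proposition}\label{ihara}
\begin{enumerate}
\item As Galois modules, $M_0\cong(T_i^\vee)^r$ and $M/M^\bullet\cong(T_i^\vee)^{2r}$. There is an isomorphism $M^\bullet\cong\rho_R^\vee\otimes_R\cS_\fm$ under which $\delta$ is the inclusion of the $\sigma$-fixed part.
\item Every $g\in(\cS/\ell)[\fm]$ equals $\chi_i\circ f|_\sZ$ for some morphism $f:X\to E_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Proposition \ref{facts}, Lemma \ref{rigid} and the Jacquet--Langlands correspondence, each root of $P$ occurs in $\cS_\fm$ with multiplicity $r$, and its Galois representation occurs $r$ times in $M$. The point $t=0$ does not occur in $\cS_\fm$, and its Galois representation occurs $r$ times in $M_0$ and $2r$ times in $M$. Since $W_i$ is absolutely irreducible, the Galois group acts on $M$ through the full matrix algebra $\mathrm{End}_R(\rho_R^\vee)$. This gives the first two isomorphisms, and shows that $M^\bullet$ is the tensor product of $\rho_R^\vee$ with its own $\sigma$-fixed part.

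The map $\delta:\cS_\fm\to M$ is injective with torsion-free cokernel. Its image lies in $M^\bullet$ and is fixed by $\sigma^2$, hence by $\sigma$. By comparing ranks it is the whole fixed part.

(2) We compare discriminants, all taken up to units. The Poincar\'e pairing on $M$ is perfect. Let $\delta^*:M\to\cS_\fm$ be the adjoint of $\delta$. We have $\delta^*\delta=0$. As the model of $Y$ is regular, the Picard--Lefschetz formula says that $\tau-1$ is a unit multiple of $\delta\delta^*$. By (1) we have $(\tau-1)M^\bullet=t\,\delta(\cS_\fm)$, so $\delta^*M^\bullet=t\cS_\fm$. The discriminant of $M^\bullet$ is therefore $\det(t\mid\cS_\fm)^2=P(0)^{2r}$.

The orthogonal complement $M^\circ$ of $M^\bullet$ has the same discriminant. It contains $d_1^*M_0\oplus d_2^*M_0$ with finite index. The Gram matrix of this sublattice is that of $M_0$ tensored with $\left(\begin{smallmatrix}q+1&a_\fp\\a_\fp&q+1\end{smallmatrix}\right)$, where $a_\fp=a_\fp(E_i)$, so its discriminant is $(q+1-a_\fp)^{2r}$. By Lemma \ref{ring} the index is one.

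Now let $g\in(\cS/\ell)[\fm]$. It is orthogonal to $t\cS_\fm$, so $\delta g$ is orthogonal to $M^\bullet$ and lies in $M^\circ/\ell$. Thus $\delta g=d_1^*y_1+d_2^*y_2$ for unique $y_1,y_2\in M_0/\ell$. These are fixed by $\sigma^2$, hence by $\sigma$. Restricting to $i_1(\sX)$ gives $y_1=-\Phi^*y_2=-y_2$.

The $\sigma$-fixed line of $W_i^\vee$ is spanned by $u_i$. By (1) and Lemma \ref{param}, $y_2=u_if^*\kappa_i$ for some $f$, which we can choose with class in the $\fm$-part of the Hecke module $\mathrm{Mor}(X,E_i)/\ell$. Then $\chi_i\circ f|_\sZ$ lies in $\cS_\fm/\ell$. By \eqref{chi} and \eqref{ES}, its image under $\delta$ is $d_2^*y_2-d_1^*y_2=\delta g$. So it equals $g$.
\end{proof}

\section{A reciprocity law for diagonal cycles}\label{sec:rec}
\begin{theorem}\label{rec}
Suppose that $\theta(f_1,f_2,f_3)=0$ for all morphisms $f_i:X\to E_i$ and for all morphisms $f_i:Y\to E_i$. Then $I(g_1,g_2,g_3)=0$ for all $g_i\in(\cS/\ell)[\fm_i]$.
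\end{theorem}
\begin{proof}
We use the notation $\fm$, $M_0$, $M$, $M^\bullet$ for $i=2$, and write $e$ for the projector onto the $\fm$-part of a Hecke module. Put $\Lambda=T_1\otimes T_3$, so that $\Lambda\otimes T_2^\vee=T$. For $i=1,3$ choose $f_i:X\to E_i$ with $\chi_i\circ f_i|_\sZ=g_i$, by Proposition \ref{ihara}.

\emph{Step 1: a global class.} On the integral models of $X$ and $Y$ consider the classes of degree two with coefficients in $\Lambda$
\[
a=f_1^*\kappa_1\cup f_3^*\kappa_3,\qquad b=d_1^*f_1^*\kappa_1\cup d_2^*f_3^*\kappa_3 .
\]
They vanish on the geometric generic fibres, since no open subgroup of $\rmG_F$ fixes a non-zero vector of $\Lambda(-1)$. By the Leray spectral sequence they define classes
\[
ea\in\rmH^1(U,\Lambda\otimes M_0),\qquad eb\in\rmH^1(U',\Lambda\otimes M).
\]
By Poincar\'e duality and Lemma \ref{param}, any Galois map from $M_0$ or $M$ to $T_2^\vee$ is a combination of cup products with classes $f_2^*\kappa_2$. It sends $ea$ or $eb$ to a combination of classes $\theta$, which vanish by hypothesis. By Proposition \ref{ihara}(1), it follows that $ea=0$ and that $eb$ comes from a class $b^\bullet\in\rmH^1(U',\Lambda\otimes M^\bullet)$.

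\emph{Step 2: the special fibre.} Let $\sA=\sE_1\times\sE_3$ and $\sD=\sA(k')$, and let $f=(f_1,f_3):(\sX,\sZ)\to(\sA,\sD)$. Put $\beta=\phi\kappa_1\cup\kappa'_3\in\rmH^2(\sA,\sD;\Lambda)$. Since $f_1d_1i_2=\phi f_1$, equation \eqref{ES} gives
\[
b|_\sY=(1\otimes\phi)\,d_1^*a+\ext(f^*\beta).
\]
As $\rmH^2(\sD,\Lambda)=0$, we can lift $\phi\kappa_1\cup\kappa_3$ to a class $\beta'\in\rmH^2(\sA,\sD;\Lambda)$. Then
\[
\beta=(1\otimes(1-\phi^2))\beta'+\partial\gamma\qquad\text{for some }\gamma\in\rmH^1(\sD,\Lambda).
\]
The class $f^*\beta'$ lifts $(\phi\otimes1)a$. So it is geometrically trivial and lies in $\rmH^1(k',\Lambda\otimes\rmH^1(\overline\sX,\overline\sZ))$. We have $ea=0$ and an exact sequence
\[
0\to\cS_\fm\to\rmH^1(\overline\sX,\overline\sZ;\ZZ_\ell)_\fm\to M_0\to0 .
\]
Hence $ef^*\beta'=\partial\gamma'$ for some $\gamma'\in\rmH^1(k',\Lambda\otimes\cS_\fm)$. It follows that the restriction of $eb$ to $F'_\fp$ is the unramified class $\delta\zeta$, where
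\[
\zeta=ef^*\gamma+(1\otimes(1-\phi^2))\gamma'\in\rmH^1(k',\Lambda\otimes\cS_\fm).
\]
By weights, $\rmH^0(F'_\fp,\Lambda\otimes M/M^\bullet)=0$. So the restriction of $b^\bullet$ to $F'_\fp$ also equals $\delta\zeta$, now as a class with coefficients in $\Lambda\otimes M^\bullet$.

\emph{Step 3: the class $\zeta$ modulo $\ell$.} Apply $u=u_1\otimes u_3:\Lambda\to\FF_\ell$, which kills the image of $1\otimes(1-\phi^2)$. We identify $\rmH^1(\sD,\FF_\ell)$ with functions on $\sD$ by evaluating on Frobenius. By Lang's theorem a class in $\rmH^1(\sA,\FF_\ell)$ restricts to a constant plus a homomorphism, that is, to a linear combination of $1,\chi_1,\chi_3$. The class $u_1\kappa_1$ restricts to a non-zero multiple of $\chi_1$. By \eqref{chi},
\[
\partial(u\gamma)=u\beta=u_1\kappa_1\cup\partial\chi_3=\partial(c\,\chi_1\chi_3)\qquad\text{with }c\in\FF_\ell^\times .
\]
So $u\gamma-c\chi_1\chi_3$ is a linear combination of $1,\chi_1,\chi_3$. These pull back to $1,g_1,g_3$, which are all killed by $e$. Therefore $u\zeta=c\,e(g_1g_3)$.

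\emph{Step 4: conclusion.} The functional $\langle\cdot,g_2\rangle:\cS_\fm\to\FF_\ell$ is $R$-linear. By Proposition \ref{ihara}(1) it induces a Galois map $M^\bullet\to W_2^\vee$, which sends $\delta(\cS_\fm)$ into the $\sigma$-fixed line. Let $b_0\in\rmH^1(U',W)$ be the image of $b^\bullet$. By Step 2 it is unramified at $\fp$, and $\fin(b_0)\in L_2$. By (G1), $u$ identifies $\rmH^1(k',W_1\otimes W_3)$ with $\FF_\ell$. So by Step 3, $\fin(b_0)$ is a generator of $L_2$ multiplied by
\[
\langle e(g_1g_3),g_2\rangle=I(g_1,g_2,g_3).
\]
But $b_0$ lies in $\rmH^1(U,W)=\FF_\ell s$. By \eqref{notL2} it is zero, and the period vanishes.
\end{proof}

\section{Non-vanishing of Gross--Kudla periods}\label{sec:period}
For each $i$ we choose a root $t_i\in\cO$ of the polynomial $P_i$ of Lemma \ref{ring}. Let $\rho'_i$ and $\pi'_i$ be the corresponding representations. They do not depend on $K$. By Lemma \ref{rigid}, $\pi'_i$ transfers to a representation $\Pi_i$ of $G(\Adel)$, trivial at $\infty$ and $\fp$. By the same lemma and Prasad's theorem, $\Pi_{1,v}\otimes\Pi_{2,v}\otimes\Pi_{3,v}$ has a non-zero invariant linear form for every $v$.

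For $v\in S'$, compact subgroups of $G(F_v)$ have pro-order prime to $\ell$, by (G1). We choose the Haar measure giving a maximal one volume $1$, so all of them that are open have unit volume. Each $\Pi_{i,v}$ has irreducible reduction, so it has a stable $\cO$-lattice $\Lambda_{i,v}$, unique up to scaling. The $\cO$-valued functions in $\Pi_i$ that are spherical outside $S'$ can thus be identified both with $\bigotimes_{v\in S'}\Lambda_{i,v}$ and with the smooth dual $\bigotimes_{v\in S'}\Lambda^\vee_{i,v}$. On vectors of level $K_B$, the pairing $\langle\ ,\ \rangle$ is then $\eta_i$ times the canonical pairing, for some $\eta_i\in\cO$. For pure tensors $\varphi_i,\varphi'_i$ put
\[
\alpha_v=\int_{G(F_v)}\prod_{i=1}^3(g\varphi_{i,v},\varphi'_{i,v})\,dg .
\]
The integral converges absolutely by temperedness.

\subsection{Ichino's formula}
We write $\doteq$ for equality up to a product of powers of $-1$, $2$, $q^{1/2}$ and the $q_v\pm1$ for $v\in S'$. Such a factor is an $\ell$-adic unit.

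\begin{theorem}\label{ichino}
For pure tensors of level $K_B$ we have
\[
I(\varphi_1,\varphi_2,\varphi_3)\,I(\varphi'_1,\varphi'_2,\varphi'_3)\doteq
L^{S'}(\tfrac12,\pi'_1\times\pi'_2\times\pi'_3)\prod_{i=1}^3\frac{\eta_i}{L^{S'}(1,\pi'_i,\Ad)}\prod_{v\in S'}\alpha_v .
\]
\end{theorem}
\begin{proof}
This is the formula of \cite{Ich}, which is stated there for number fields. We go through its derivation, following \cite{HK,Ich,YZZ}, with the inputs that apply to $F$. Put $\zeta_0=\zeta_F^{S'}(2)$. For each group below that is isogenous to a product of $n$ forms of $\SL_2$, the Tamagawa measure is $\doteq\zeta_0^{-n}$ times the product of the local measures. The additive character attached to $dz$ is unramified outside $S$.

Let $\omega$ be the Weil representation for the norm form of $B$, extended to similitudes. Here $(b,b')$ acts on $B$ by $x\mapsto bxb'^{-1}$. Take a factorizable Schwartz function $\Psi_i$ on $B(\Adel)$ and a factorizable form $h_i\in\pi'_i$ with Whittaker function $w_i$, both unramified outside $S'$. The theta lift $\vartheta_i$ of $h_i$ is a function on $G(\Adel)^2$, and such lifts span the vectors of $\Pi_i\otimes\Pi_i$ that are spherical outside $S'$. Waldspurger's normalization of this lift is proved over $F$ in \cite[\S2]{CW}. It says that for $b\in\prod_{v\in S'}G(F_v)$,
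\begin{equation}\label{shimizu}
\int_{G(F)\backslash G(\Adel)}\vartheta_i(xb,x)\,dx\doteq\zeta_0^{-2}L^{S'}(1,\pi'_i,\Ad)\prod_{v\in S'}\beta_{i,v}(b_v).
\end{equation}
Here, with $N$ the upper unipotent subgroup and $\det g_b=\Nrd b$,
\[
\beta_{i,v}(b)=\int_{N\backslash\SL_2(F_v)}w_{i,v}(gg_b)\,\omega(gg_b,(b,1))\Psi_{i,v}(1)\,dg .
\]

Let $G'\subset\mathrm{GSp}_6$ be the group of triples in $\GL_2^3$ with equal determinants, and let $\Psi=\bigotimes\Psi_i$. The norm form of $B$ is anisotropic, so the Siegel--Weil formula of \cite{Wei15} applies: the theta integral of $\Psi$ is half the central value of the associated Siegel Eisenstein series. Interchanging the order of integration, the integral of $\vartheta_1\vartheta_2\vartheta_3$ over $(G(F)\backslash G(\Adel))^2$ is therefore $\doteq$ the integral of $h_1h_2h_3$ against this Eisenstein series over $G'$ modulo its centre. Garrett's unfolding and the unramified computation \cite{PSR}, which do not depend on the characteristic (see also \cite{Wei14}), give
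\begin{equation}\label{garrett}
\int\vartheta_1\vartheta_2\vartheta_3\doteq\zeta_0^{-5}L^{S'}(\tfrac12,\pi'_1\times\pi'_2\times\pi'_3)\prod_{v\in S'}Z_v,
\end{equation}
\[
Z_v=\int_{F_v^\times N_0\backslash G'(F_v)}\prod_iw_{i,v}(g_i)\int_{B_v}\omega(g,(b_g,1))\Psi_v(x,x,x)\,dx\,dg .
\]
Here $N_0\subset N^3$ is the subgroup whose entries sum to zero, and $\Nrd b_g=\det g$. The integral over $g$ converges absolutely by temperedness.

Integration over $N^3/N_0$ is a Fourier inversion, which restricts $x$ to $\Nrd x=1$. Now split the integral over $g$ according to the square class of $\det g$. The elements $x^{-1}b_g$ run over $G(F_v)$, and we get $Z_v\doteq\int_{G(F_v)}\beta_{1,v}\beta_{2,v}\beta_{3,v}\,db$. Substitute \eqref{shimizu} into \eqref{garrett}, and extend by linearity to $\vartheta_i=\varphi_i\otimes\varphi'_i$. Since an integral over $G(F)\backslash G(\Adel)$ is $\doteq\zeta_0^{-1}$ times the sum over $\sZ(k')$, the powers of $\zeta_0$ cancel and the formula follows.
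\end{proof}

\subsection{Local integrals}
\begin{lemma}\label{local}
For each $v\in S'$ there are $\varphi_{i,v}\in\Lambda_{i,v}$ and $\varphi'_{i,v}\in\Lambda^\vee_{i,v}$ with $\ord\alpha_v\le0$.
\end{lemma}
\begin{proof}
We drop the index $v$ from the representations and vectors. By linearity we may use arbitrary vectors of $\bigotimes\Lambda_i$ and its dual. For a compact subgroup $J$, the projectors onto $J$-isotypic parts are defined over $\cO$. So if $\bigotimes\Pi_i$ has non-zero $J$-invariants, there are integral invariant vectors with pairing $1$. This settles the case of compact $G(F_v)$. Assume from now on that $G(F_v)=\PGL_2(F_v)$. Up to reordering there are three cases.

\emph{$\Pi_3$ is supercuspidal.} It is compactly induced from an irreducible representation $\lambda$ of a compact open subgroup $J$. By Frobenius reciprocity $\lambda$ occurs once in $\Pi_3$, and $\Pi_1\otimes\Pi_2\otimes\lambda$ has non-zero $J$-invariants. The matrix coefficients of $\Pi_3$ coming from $\lambda$ are supported in $J$. So we can achieve $\alpha_v=\vol(J)$.

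\emph{$\Pi_3$ is a principal series} (compare \cite[\S3.4]{MV}). We may take for $\Lambda_3$ and its dual the $\cO$-valued functions in the induced models. Let $Q=\{\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)\}$ be the Borel subgroup, $\varpi$ a uniformizer and $\psi$ an unramified additive character. Let $Q_n\subset Q$ be given by $y\in1+\varpi^n\cO_{F_v}$ and $x\in\varpi^{-n}\cO_{F_v}$, with $n\ge1$ so large that the inducing character is trivial on $Q_n$.

In the Kirillov model of $\Pi_1$, the eigenspace of $Q_n$ for the character $\psi(x)$ is spanned by the characteristic function of $1+\varpi^n\cO_{F_v}$. Let $\varphi_1$ be an integral generator and $\varphi'_1$ the dual eigenvector. On $Q$ their matrix coefficient is $\psi(x)\mathbf 1_{Q_n}$. Choose $\varphi_2,\varphi'_2$ in the same way for $\psi^{-1}$. The product $c(g)$ of the two matrix coefficients then equals $\mathbf 1_{Q_n}$ on $Q$.

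Let $N^-$ be a compact open subgroup of the lower unipotent group that fixes these four vectors. Let $\varphi_3$ and $\varphi'_3$ be supported on $QN^-$ and equal to $1$ on $N^-$. Up to a unit, $(g\varphi_3,\varphi'_3)$ is the average of $\varphi_3(n^-g)$ over $n^-\in N^-$. So $\alpha_v$ is a unit times $\int c(g)\varphi_3(g)\,dg=\vol(Q_nN^-)$, which is a unit.

\emph{All three are twists of $\St$.} Let $\xi$ be the product of the twisting characters. It is non-trivial, as there is an invariant form. Suppose that $\xi$ is unramified, and take vectors fixed by an Iwahori subgroup $J$. The matrix coefficient of $\St$ is $(-q_v)^{-n}$ on affine Weyl elements of length $n$, and the Atkin--Lehner element acts by $-1$. Summing over the double cosets gives
\[
\alpha_v=2\vol(J)\Bigl(1+2\sum_{n\ge1}(-q_v^{-2})^n\Bigr)=2\vol(J)\frac{q_v^2-1}{q_v^2+1},
\]
which has valuation at most $0$.

Suppose that $\xi$ is ramified. It is tame. Let $J=\PGL_2(\cO_{F_v})$ with first congruence subgroup $J_1$, so that $\mathrm{st}=\St^{J_1}$ is the Steinberg representation of $J/J_1$. The permutation representation $(1\oplus\mathrm{st})^{\otimes3}$ contains the regular representation, hence $\xi\circ\det$. This character does not occur in $1$, $\mathrm{st}$ or $\mathrm{st}^{\otimes2}$, so it occurs in $\mathrm{st}^{\otimes3}$. Take corresponding eigenvectors with pairing $1$. For $n\ge1$, the operator $\mathrm{diag}(\varpi^n,1)$ followed by projection to $\mathrm{st}$ factors through the unipotent invariants of $\mathrm{st}$. The diagonal torus of $J$ acts trivially on these, whereas $\xi\circ\det$ is non-trivial on it. So only $J$ contributes to the integral, and $\alpha_v=\vol(J)$.
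\end{proof}

\subsection{The period modulo $\ell$}
\begin{theorem}\label{period}
If $K$ is small enough, there are $g_i\in(\cS/\ell)[\fm_i]$ with $I(g_1,g_2,g_3)\ne0$.
\end{theorem}
\begin{proof}
Choose local vectors as in Lemma \ref{local}, and choose $K$ so that it fixes them. We bound the remaining terms of Theorem \ref{ichino}.

\emph{The Petersson norms.} Write $P_i(t)=(t-t_i)Q_i(t)$. Let $\varphi\in\cS\otimes\cO$ be a primitive vector belonging to $\Pi_i$. As the pairing is perfect, there is $y\in\cS_{\fm_i}\otimes\cO$ with $\langle\varphi,y\rangle=1$. Then $Q_i(t)y$ is an integral vector of $\Pi_i$, and $\langle\varphi,Q_i(t)y\rangle=P'_i(t_i)$. So $\eta_i$ divides $P'_i(t_i)$. By Lemma \ref{ring},
\begin{equation}\label{b1}
\ord\eta_i-\ord L^{S'}(1,\pi'_i,\Ad)\le-\ord t_i .
\end{equation}

\emph{The central value.} Let $T'=\rho'_1\otimes\rho'_2\otimes\rho'_3(-1)$ and $T''=T'\otimes\QQ_\ell/\ZZ_\ell$. The Frobenius lift $\sigma$ at $\fp$ acts diagonally on $T'$ with eigenvalues $q^{-1},1,q,q^2$. In the natural bases, the component of $\tau-1$ from the $1$-eigenspace to the $q$-eigenspace is
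\[
\begin{pmatrix}0&t_3&t_2\\t_3&0&t_1\\t_2&t_1&0\end{pmatrix},
\]
with determinant $2t_1t_2t_3\ne0$. So $\rmH^0(F_\fp,T'')$ has length at most $\ord(t_1t_2t_3)$. By duality and the Euler characteristic formula, $T'\otimes\QQ_\ell$ has no cohomology over $F_\fp$. Hence $\rmH^1(F_\fp,T'')$ is dual to $\rmH^1(F_\fp,T')\cong\rmH^0(F_\fp,T'')$, and has the same length.

We claim that $\rmH^1(U',T'')\to\rmH^1(F_\fp,T'')$ is injective. An element of the kernel killed by the maximal ideal comes from a class $c\in\rmH^1(U',W)$, with scalars extended to the residue field of $\cO$. Locally at $\fp$, $c$ is the coboundary of a division point of an element of $\rmH^0(F_\fp,T'')$. The $\sigma$-fixed part of $T''$ is divisible, so we can take this division point to be $\sigma$-fixed. Then $\fin(c)=0$, and $c=0$ because $\fp$ is admissible. This proves the claim. By \eqref{length},
\begin{equation}\label{b2}
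\ord L^{S'}(\tfrac12,\pi'_1\times\pi'_2\times\pi'_3)\le\ord(t_1t_2t_3).
\end{equation}

By \eqref{b1}, \eqref{b2} and Lemma \ref{local}, the right side in Theorem \ref{ichino} has valuation at most $0$. Both periods on the left are integral, so they are units. The reduction of $\varphi_i$ lies in the scalar extension of $(\cS/\ell)[\fm_i]$, and the theorem follows by trilinearity.
\end{proof}

\section{Applications to the Tate conjecture}
\subsection{Proof of Theorem \ref{main}}\label{sec:proof}
By Lemma \ref{reduce} we may assume (c). Fix a good prime $\ell$ and a constant extension $F_m$ of degree $m$ as in Proposition \ref{admissible}. By Theorems \ref{rec} and \ref{period}, there is a modular curve $X_1$ over $F_m$ with morphisms $f_i$ to the $E_i$ such that $\theta(f_1,f_2,f_3)\ne0$. We may assume that $X_1$ is connected. The class is not torsion, since $W$ has no invariants. The lines of Tate classes over $F$ and over $F_m$ coincide. So the push-forward $Z_1$ of $X_1$ to $A$ has $m$ times this class. Put $Z=\varepsilon Z_1$. This proves (1) for our prime $\ell$.

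For the other primes we use an intersection number. Let $F'/F_m$ be a sufficiently large finite separable extension, and let $X_2$ be a geometrically connected component of $X_1\otimes F'$. By \cite[\S\S6--7]{GS}, $X_2^3$ has a strictly semistable projective model $\cV$ whose fibre components are obtained from products of curves by blowing up smooth centres. Moreover the modified diagonal extends to a $\QQ$-cycle $\Delta$ on $\cV$ whose restriction to each fibre component is numerically trivial. These restrictions are homologically trivial by \cite{Tat}.

Shrink $U$ so that the $f_i$ define a proper map $f:\cV_U\to\cA$. Let $\ell'\nmid q$ be any prime, and use cohomology with coefficients in $\QQ_{\ell'}(2)$. By weights, the unit part of $\rmH^4$ of a fibre injects into the sum over its components. So the class of $\Delta$ comes from a class $\Delta_c$ in the unit part of $\rmH^4_c(\overline\cV_U)$.

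The correction terms of the modified diagonal have a constant coordinate. They contribute nothing to $\theta$, because $T_i\otimes T_j(-1)$ has no invariants over $F'$ for $i\ne j$. So $\varepsilon f_*\Delta_c\in\rmH^1_c(\Ubar,V)$ lifts a non-zero multiple of the class of $Z$. Let $Z'$ be an extension of $f^*Z$ to $\cV$. By the projection formula, the rational number $\Delta\cdot Z'$ is the Poincar\'e pairing of $\varepsilon f_*\Delta_c$ with the class of $Z$. The unit parts of $\rmH^1_c(\Ubar,V)$ and $\rmH^1(\Ubar,V)$ are isomorphic and mutually dual lines. So the $\ell'$-adic class of $Z$ is non-zero if and only if $\Delta\cdot Z'\ne0$. This condition does not depend on $\ell'$, which proves (1).

Suppose that a non-zero multiple of $Z$ is algebraically trivial. Over some finite extension of $F$, its class then comes from a Galois map $V_\ell J\to V$, where $J$ is a Jacobian. By (1) this map is non-zero. It is surjective, since by (G2) $V$ is irreducible over every finite extension. So the Frobenius eigenvalues on $V$ are algebraic integers. This is false at a place $v$ where the three curves are ordinary, as one eigenvalue is the product of the three unit roots divided by $q_v$. This proves (2).\qed

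\subsection{Proof of Corollary \ref{tate}}\label{sec:app}
We show that the whole unit part of $\rmH^4(\overline\cA,\QQ_\ell(2))$ is algebraic. By the Leray spectral sequence and the K\"unneth formula,
\[
\rmH^4(\overline\cA,\QQ_\ell(2))=\QQ_\ell^3\oplus\rmH^1(\Ubar,V)\oplus\bigoplus_{i=1}^3\rmH^1(\Ubar,T_i\otimes\QQ_\ell)^{\oplus2}.
\]
The first summand is spanned by the classes of the three factors $\cE_i\subset\cA$. The unit part of the second is zero or is spanned by the cycle of Theorem \ref{main}. The unit part of $\rmH^1(\Ubar,T_i\otimes\QQ_\ell)$ has dimension at most one, and is spanned by $E_i(F)$ by \cite{Qiu}. This proves the first assertion.

Let $\cV$ be a compactification as in the statement, with boundary components $D_j$. The sequence
\[
\bigoplus_j\rmH^2(\overline D_j,\QQ_\ell(1))\to\rmH^4(\overline\cV,\QQ_\ell(2))\to\rmH^4(\overline\cA,\QQ_\ell(2))
\]
is exact. The unit part of $\rmH^2(\overline D_j,\QQ_\ell(1))$ is spanned by divisors. Indeed this holds for products of curves by \cite{Tat}, and it is a birational property that descends along extensions of $k$. Cycles on $\cA$ extend to $\cV$, so the unit part of the middle term is algebraic.\qed

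\end{document}
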